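\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=25truemm]{geometry}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\J}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\la}{\lessapprox}

\begin{document}

\begin{flushleft}
{\bf\Large Decay and scattering of small solutions to nonlinear Schr\"odinger equations for all short-range powers up to dimension eight}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It has been conjectured that small solutions of $i\partial_tu+\Delta u=\lambda|u|^\alpha u$, $\lambda\in\C$, are global and scatter whenever $\alpha>2/d$. This was known for $d\le3$. In higher dimensions the obstacle is the singularity of the nonlinearity at the zeros of the solution. We prove the conjecture for $d=4,5,6,7$, and for radial data when $d=8$. We also show that a solution of size $\ep$ differs from the free solution by $O(\ep^{1+\alpha}\J t^{-d/2})$ in $L^\infty$. This estimate is false for $d\ge9$ and $\alpha$ close to $2/d$, even for radial Schwartz data. The proof controls the high temporal frequencies of the pseudo-conformal transform in Morrey-type norms. Such frequencies are created only near zeros which move, and we show that those zeros are sparse.
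\end{abstract}

\begin{flushleft}
{\em Keywords and phrases:} nonlinear Schr\"odinger equation; small data scattering; short-range nonlinearity; Strauss exponent.\\
{\em Mathematical Subject Classification:} Primary 35Q55; Secondary 35B40, 35P25.
\end{flushleft}

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\lambda|u|^\alpha u,\qquad u(0)=u_0,
\end{equation}
where $(t,x)\in\R\times\R^d$, $\alpha>0$ and $\lambda\in\C\setminus\{0\}$. If $u$ decays like a free wave, then $\|u(t)\|_{L^\infty}^\alpha$ is integrable at infinity exactly in the \emph{short-range} case $\alpha>2/d$. For $\alpha\le2/d$ scattering fails \cite{St1,Ba}. The question is whether, for every $\alpha>2/d$, all data which are small in a sufficiently strong norm give global scattering solutions. This is stated as a conjecture in \cite{CCDW,CN}.

Strauss \cite{St2} treated the powers above the positive root of $d\alpha^2+(d-2)\alpha=4$, now called the Strauss exponent. Cazenave and Weissler \cite{CW}, Ginibre, Ozawa and Velo \cite{GOV}, and Nakanishi and Ozawa \cite{NO} went below it by working in weighted spaces. Their results prove the conjecture for $d\le3$. For $d\ge4$, the best range we know of is
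\[
\alpha>\min\Big(\frac8{d+2+\sqrt{d^2+4d+36}},\ \frac8{d+\sqrt{d^2+16d}}\Big),
\]
due to \cite{GOV,NO} and to Cazenave, Correia, Dickstein and Weissler \cite{CCDW}; see also \cite{BFGV}. It leaves a gap above $2/d$ in every dimension $d\ge4$. Two kinds of results cover the gap under further assumptions. For $\lambda>0$, the pseudo-conformal law gives scattering in $L^2$ and in $H^1$, without pointwise decay \cite{TY,BGTV}. For all $\lambda$, Cazenave and Naumkin \cite{CN} construct scattering solutions which have no zeros.

Kawamoto, Masaki and Miyazaki \cite{KMM} recently went below the Strauss exponent for homogeneous nonlinearities without gauge invariance, again for $d\le3$. Their argument differentiates the nonlinearity in time and requires its degree to be at least two. As they point out, this excludes all mass-subcritical powers when $d\ge4$. Our purpose is to pass this barrier for the model equation \eqref{NLS}.

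\subsection{Main results}

Let $U(t)=e^{it\Delta}$ and $\|f\|_{H^{k,k}}=\|f\|_{H^k}+\|\J x^kf\|_{L^2}$. A solution means a function in $C_tL^2_x\cap L^\infty_{t,x}$ which satisfies the Duhamel formula. Solutions are unique by Gronwall's inequality.

\begin{Thm}[Decay and scattering]\label{T1}
Let $4\le d\le8$ and $\alpha>2/d$. There are $\ep_0,C>0$ with the following property. Suppose that $\ep:=\|u_0\|_{H^{10,10}}\le\ep_0$ and, if $d=8$, that $u_0$ is radial. Then \eqref{NLS} has a global solution, and
\begin{equation}\label{decay}
\|u(t)-U(t)u_0\|_{L^\infty}\le C\ep^{1+\alpha}\J t^{-d/2}\qquad(t\in\R).
\end{equation}
Moreover, there are $u_\pm\in H^{1,1}$ such that
\[
\|U(-t)u(t)-u_\pm\|_{H^{1,1}}\le C\ep^{1+\alpha}\J t^{1-d\alpha/2}\qquad(\pm t\ge0).
\]
\end{Thm}

The theorem does not extend to any higher dimension.

\begin{Thm}[Failure of \eqref{decay} for $d\ge9$]\label{T2}
Let $d\ge9$, $\frac2d<\alpha<\frac{d-6}{d+4}$ and $k\in\mathbb N$. There are no $\ep_0,C>0$ such that every radial Schwartz function $u_0$ with $\ep:=\|u_0\|_{H^{k,k}}\le\ep_0$ gives a solution on $[0,\infty)$ satisfying \eqref{decay}.
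\end{Thm}

The interval of powers in Theorem \ref{T2} is nonempty exactly when $d\ge9$. Thus, for radial data in dimension $d\ge4$, the estimate \eqref{decay} holds for all short-range powers if and only if $d\le8$.

\begin{Rem}
(1) Theorem \ref{T1} includes the focusing case and the amplifying case $\operatorname{Im}\lambda>0$. In the latter case every nonzero $H^1$-solution blows up in finite or infinite time if $\alpha<2/d$ \cite{CCDW}. So $2/d$ is the Fujita-type exponent in the dimensions covered by the theorem.

(2) We do not settle the nonradial case for $d=8$. Theorem \ref{T2} disproves \eqref{decay}; it does not assert that scattering itself fails. We have not optimized the space $H^{10,10}$.
\end{Rem}

\subsection{Difficulty with Sobolev estimates}

The pseudo-conformal transform turns \eqref{NLS} into
\begin{equation}\label{PC}
i\partial_tv+\Delta v=\bar\lambda\,t^{d\alpha/2-2}|v|^\alpha v,\qquad0<t\le1,
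\end{equation}
and the decay of $u$ into the boundedness of $v$. When $\alpha$ is close to $2/d$, the coefficient is barely integrable and the critical Sobolev index at $t=0$ is close to $d/2$. The nonlinearity, however, is only $C^{1+\alpha}$.

For the autonomous equation one can trade two space derivatives for one time derivative \cite{Ka,Pe}. Here a time derivative makes the coefficient nonintegrable. Indeed, near $t=0$ equation \eqref{PC} behaves like an ordinary differential equation, which turns a simple zero $x_1$ into $x_1+c|x_1|^\alpha x_1+\cdots$. One should therefore not expect $v$ to stay bounded in $H^{d/2}$. For the loss of regularity at zeros see also \cite{CDW}.

\subsection{Outline of the method}

This subsection is informal. The singularity just described is harmless, since it does not travel. A wave of frequency $N\gg T^{-1/2}$ is emitted at time $T$ only if the nonlinearity has temporal frequency $N^2$. Such a frequency is created only at points $x$ where $t\mapsto v(t,x)$ passes close to zero. We call these points \emph{moving zeros}.

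Put $M=N\sqrt T$. The waves which can reach a given point come from a ball of radius $NT$, and focusing can amplify them by $M^d$. Three facts work against this.
\begin{enumerate}
\item The nonlinearity is odd, so the even part of $v$ about any point satisfies a linear differential inequality. As a result, $v$ behaves like a $C^2$ function at a moving zero. It varies by about $M^{-4}$ in time $N^{-2}$.
\item The moving zeros fill a fraction $M^{-1}$ of the ball.
\item At each of them, $v$ is as small as $M^{-4}$ during a fraction $M^{-2}$ of the time.
\end{enumerate}
So the source has mean size $M^{-7-4\alpha}$. We recover this gain in full for radial solutions, and $M^{-6-4\alpha}$ in general. Since $\alpha>1/4$, this is enough for $d\le8$ and for $d\le7$, respectively.

Several tools are classical. Facts 1 and 2 are proved by polynomial approximation in the manner of Campanato \cite{Cam}, with a covering argument of the kind used for nodal sets \cite{NV}. The nonlinearity is linearized in the manner of Bony \cite{Bo}, but in the time variable. Theorem \ref{T2} is a focusing effect related to dispersive blow-up \cite{BPSS}. As in \cite{Lee}, it is detected on the first Picard iterate.

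Section \ref{S2} collects linear estimates and two elementary lemmas. Theorem \ref{T1} is proved in Section \ref{S3}, and Theorem \ref{T2} in Section \ref{S4}.

\section{Preliminaries}\label{S2}

\subsection{Notations}

Fix an even $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The letters $N,n$ denote elements of $\{1,2,4,\dots\}$, and $J$ denotes an exponent which may be taken as large as we wish. The operators $P_{\le N}$ and $Q_{\le N}$ multiply $e^{i(x\cdot\xi-t\sigma)}$ by $\chi(|\xi|/N)$ and $\chi(|\sigma|^{1/2}/N)$, respectively. Set $P_1=P_{\le1}$ and, for $N\ge2$,
\[
P_N=P_{\le N}-P_{\le N/2},\qquad Q_N=Q_{\le N}-Q_{\le N/2}=Q_N^++Q_N^-,
\]
where $Q_N^\pm$ is the part with $\pm\sigma>0$. On free waves $Q_N^+=P_N$ and $Q_N^-=0$. For $N\ge8$ let $\tilde Q_N=\sum_{N/4\le n\le4N}Q_n^+$. Then
\begin{equation}\label{nonres}
\big|\sigma-|\xi|^2\big|\gtrsim N^2+|\sigma|\quad\text{on the support of the symbol of }(1-\tilde Q_N)P_N.
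\end{equation}

We write $\fint$ for an average and put
\[
\|f\|_{[R]}=\sup_x\Big(\fint_{B(x,R)}|f|^2\Big)^{1/2},\qquad
\|f\|_{[T,R]}=\sup_x\Big(\fint_T^{2T}\!\!\fint_{B(x,R)}|f|^2\Big)^{1/2}.
\]
Convolution in $x$ with an integrable kernel is bounded in these norms. We have $\|f\|_{[R]}\lesssim R^{-d/2}\|f\|_{L^2}$, and $\|f\|_{[R']}\lesssim\|f\|_{[R]}\le(R'/R)^{d/2}\|f\|_{[R']}$ for $R\le R'$. If $\hat f$ is supported in $|\xi|\lesssim1/R$, a reproducing kernel gives
\begin{equation}\label{Bern}
\|f\|_{L^\infty}\lesssim\|f\|_{[R]},\qquad\|Hf\|_{L^2}\lesssim\|H\|_{[R]}\|f\|_{L^2}.
\end{equation}

\subsection{Estimates on localized free waves}

\begin{Lem}\label{L:wave}
Let $R\ge1/N$, and let $\phi$ be supported in $B(0,R)$ with $\|\phi\|_{L^2}\le1$. Let $\Pi=\pi(-i\nabla/N)$ with a fixed radial $\pi\in C_c^\infty$. For $\tau\in\R$ put
\[
\psi=U(\tau)\Pi\phi,\qquad R_\tau=R+N|\tau|,\qquad\rho=R_\tau/(NR).
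\]
\begin{enumerate}
\item[(i)] If $R'\ge CR_\tau$, then $\|\psi\|_{L^2(|x|\ge R')}+N^{-d/2}\|\psi\|_{L^\infty(|x|\ge R')}\lesssim(NR')^{-J}$.
\item[(ii)] $\|H\psi\|_{L^2}\lesssim\|H\|_{[\rho]}$ for every function $H$.
\item[(iii)] If $\phi$ is radial, then $|\psi(x)|\lesssim\rho^{-1/2}(|x|+1/N)^{-(d-1)/2}$.
\item[(iv)] Suppose $|V|\le1$ and $\|V(\cdot+y)-V\|_{[r]}\le(|y|/r)^{\theta'}$ for all $y$ and $r$, where $0<\theta'\le1$. Let $\phi'=U(-\tau)P_{\le16N}(V\psi)$. Then $\|\phi'\|_{L^2(|x|\ge R')}$ is $O((R/R')^{\theta'})$ for $R'\ge R$, and $O((NR')^{-2})$ for $R'\ge CR_\tau$.
\end{enumerate}
\end{Lem}

\begin{proof}
The kernel of $U(\tau)\Pi$ is $O(N^d(N|x|)^{-J})$ for $|x|\ge CN|\tau|$, by nonstationary phase. This gives (i). Used twice, it gives the second bound in (iv), and hence all of (iv) when $\tau=0$.

For $\tau\ne0$ let $\Psi=e^{-i|x|^2/4\tau}\psi$. The explicit kernel of $U(\tau)$ shows that
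\begin{equation}\label{chirp}
|\hat\Psi(\xi)|=|2\tau|^{d/2}|(U(-\tau)\psi)(-2\tau\xi)|.
\end{equation}
Thus $\|\hat\Psi\|_{L^2(|\xi|\ge2^jR/|\tau|)}\lesssim2^{-jJ}$. Note that $\rho\sim\max(1/N,|\tau|/R)$. We obtain (ii) by applying \eqref{Bern} to $\psi$ if $1/N\ge|\tau|/R$, and to the dyadic frequency pieces of $\Psi$ otherwise. In the same way $\|\psi\|_{L^\infty}\lesssim\rho^{-d/2}$. Together with the radial inequality $|x|^{d-1}|f(x)|^2\lesssim\|f\|_{L^2}\|\nabla f\|_{L^2}$ for $f=\psi$ or $\Psi$, this gives (iii).

Finally, \eqref{chirp} with $V\psi$ in place of $\psi$ gives
\[
\|U(-\tau)(V\psi)\|_{L^2(|x|\ge R')}\lesssim\sup_{|y|\le|\tau|/R'}\|(V\Psi)(\cdot+y)-V\Psi\|_{L^2}\lesssim(R/R')^{\theta'},
\]
because $\|\nabla\Psi\|_{L^2}\lesssim R/|\tau|$ and $\|H\Psi\|_{L^2}\lesssim\|H\|_{[|\tau|/R]}$. The projection $P_{\le16N}$ preserves this bound since $R\ge1/N$.
\end{proof}

\subsection{Two lemmas on zeros}

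The first lemma is an inequality of the type considered by Lions and Villani \cite{LV}.

\begin{Lem}\label{L:LV}
Let $0<b<1$, $f\in C^2(\R^d;\C)$ and $0\le\zeta\in C_c^\infty$. Then
\[
b\int_{f\ne0}\zeta|f|^{b-1}|\nabla f|^2\le\int\zeta|f|^b|\Delta f|+\frac1{1+b}\int(\Delta\zeta)|f|^{1+b}.
\]
\end{Lem}

\begin{proof}
For $g=(|f|^2+\epsilon)^{1/2}$ one has
\[
\frac{\Delta g^{1+b}}{1+b}=g^{b-1}(|\nabla f|^2+\operatorname{Re}\bar f\Delta f)-(1-b)g^{b-3}|\operatorname{Re}\bar f\nabla f|^2\ge bg^{b-1}|\nabla f|^2-g^b|\Delta f|.
\]
Integrate against $\zeta$ and let $\epsilon\to0$.
\end{proof}

\begin{Lem}\label{L:count}
For each integer $K\ge2$ there is $\eta_K>0$ with the following property. Divide a cube $\mathcal Q\subset\R^d$ into $K^d$ equal closed cubes, and let $p\ne0$ be a complex polynomial of degree at most three. Then at most $C_dK^{d-1}$ of the small cubes contain a point where $|p|\le\eta_K\sup_{\mathcal Q}|p|$.
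\end{Lem}

\begin{proof}
Normalize $\mathcal Q=[0,1]^d$ and $\sup_{\mathcal Q}|p|=1$. By Wongkew \cite{Wo}, the $r$-neighborhood of the zero set of a nonzero real polynomial meets $\mathcal Q$ in a set of measure at most $Cr$, where $C$ depends only on $d$ and the degree. So $p$ has zeros in at most $C_dK^{d-1}$ small cubes. On the other cubes $|p|$ has a positive lower bound, which persists for nearby polynomials. The normalized polynomials form a compact set, and the claim follows.
\end{proof}

\subsection{The pseudo-conformal transform}

As is well known \cite{Ca}, the function
\begin{equation}\label{transform}
u(t,x)=(1+t)^{-d/2}e^{\frac{i|x|^2}{4(1+t)}}\,\overline{v\Big(\frac1{1+t},\frac x{1+t}\Big)}
\end{equation}
solves \eqref{NLS} on $[0,\infty)$ if and only if $v$ solves \eqref{PC} on $(0,1]$ with $v(1)=e^{i|x|^2/4}\bar u_0$. Free waves correspond to free waves, and $u_0\mapsto v(1)$ is a real-linear isomorphism of $H^{k,k}$.

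\section{Proof of the main theorem}\label{S3}

\subsection{Formulation}

Let $4\le d\le8$ and $\alpha>2/d$. Set
\[
\beta=\min(\alpha,\tfrac12),\qquad c_0=\beta-\tfrac14>0,\qquad\delta=\min(\tfrac{d\alpha}2-1,\tfrac12),\qquad\nu=\tfrac1{10}\min(c_0,\delta).
\]
We study the regularized problem
\begin{equation}\label{eq}
i\partial_tv+\Delta v=G:=\eta\,a(t)F(v),\qquad v(1)=v_1,\qquad t\in\R,
\end{equation}
with a small parameter $\eta\ge0$. Here $a\in C_c^\infty((0,\frac32))$, the function $F:\C\to\C$ is smooth in the real sense, odd and supported in $|z|\le4$, and
\begin{equation}\label{symb}
|a^{(k)}(t)|\le C_kt^{\delta-1-k},\qquad|D^kF(z)|\le C_k|z|^{1+\beta-k}\qquad(k\ge0).
\end{equation}
All constants depend on $a$ and $F$ only through the $C_k$. In particular, $F$ is bounded and Lipschitz, and
\begin{equation}\label{DF}
|DF(z)-DF(z')|\lesssim|z-z'|(|z|+|z'|)^{\beta-1}.
\end{equation}

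We use a parameter $\kappa>0$, chosen small compared with $\nu c_0$. Implicit constants may depend on $\kappa$, and $\eta$ is chosen last. We write $A\la B$ if $A\lesssim N^{C\kappa}B$ with $C$ depending only on $d$.

Let $\theta=0$ if $d=4$ and $\theta=\frac12$ otherwise. Let $\iota=\frac12$ if $d=8$ and $\iota=0$ otherwise. Then $m:=\frac d2-\theta-\iota$ lies in $[2,3]$. Define
\[
W_N(R,t)=N^{-\nu}(NR)^{\theta-\frac d2}\Big(1+\frac R{Nt}\Big)^\iota,\qquad\omega_N(t)=1+\Big(\frac{\tau_N}t\Big)^{20/\kappa},\qquad\tau_N=N^{\kappa-2}.
\]
Both $W_N$ and $\omega_N$ are nonincreasing in $t$. The following properties are immediate.
\begin{itemize}
\item[(W1)] If $R\le R'$, then $R'^{d/2}W_N(R',t)\lesssim(R'/R)^{\theta+\iota}R^{d/2}W_N(R,t)$. If also $R'\lesssim R+Nt$, the exponent $\theta+\iota$ may be replaced by $\theta$.
\item[(W2)] $W_n\le(N/n)^{3+\nu+2\iota}W_N$ for $n\le N$, and $W_n\le(N/n)^2W_N$ for $n\ge N$.
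\item[(W3)] $N^{-\nu}(NR)^{-m}\le(N^2t)^\iota W_N(R,t)$. If $NR\ge1$ and $N^2t\gtrsim1$, then $W_N(R,t)\lesssim N^{-\nu}(NR)^{-m}$.
\item[(W4)] $\|f\|_{[R]}\lesssim N^{d/2+\nu}\|f\|_{L^2}W_N(R,t)$ for $NR\ge1$.
\end{itemize}
Our norm is
\[
\|v\|_X=\|v\|_{L^\infty_tL^2_x}+\sup\frac{\|U(t_1-t)P_{\le8N}Q_N^+v(t)\|_{[R]}+\sum_\pm\|Q_N^\pm v(t)\|_{[R]}}{\omega_N(t)W_N(R,t)},
\]
where the supremum is over $N\ge2$, $R\ge1/N$, $0<t\le6$ and $0\le t_1\le6\min(t,1)$.

\begin{Prop}\label{P:key}
Let $\eta$ be small. Let $\|v_1\|_{H^{10,10}}\le1$, with $v_1$ radial if $d=8$. Suppose $v\in C(\R;H^{10})$ solves \eqref{eq} and $\|v\|_X\le1$. Then $w=v-U(t-1)v_1$ satisfies
\[
\|w\|_X+\|w\|_{L^\infty([0,4]\times\R^d)}\lesssim\eta.
\]
\end{Prop}

The hypotheses of Proposition \ref{P:key} are in force until the end of Section \ref{ss:key}. By Gronwall's inequality,
\[
\|v\|_{L^\infty H^1}\lesssim1,\qquad\|G\|_{L^1H^1}+\|w\|_{L^\infty L^2}\lesssim\eta.
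\]

\subsection{The local part and the radiation}

Fix $\varphi\in C_c^\infty((1,2))$ with integral one. By the Duhamel formula, $P_Nv=g_N+L_N$, where
\begin{align*}
g_N(t)&=\int\varphi(s)U(-s\tau_N)P_Nv(t+s\tau_N)\,ds,\\
L_N(t)&=i\int\varphi(s)\int_t^{t+s\tau_N}U(t-t')P_NG(t')\,dt'\,ds.
\end{align*}
The kernel of $U(t-t')P_N$ in the second formula is $O(N^d\J{N^{1-\kappa}x}^{-J})$, and $\int_t^{t+2\tau_N}|a|\lesssim\tau_N^\delta$. Since $\kappa\ll\delta$, we have
\begin{equation}\label{local}
\|L_N(t)\|\lesssim\eta N^{-\delta}\sup_{0\le s\le3/2}\|F(v(s))\|
\end{equation}
for the translation-invariant seminorms used below.

\begin{Lem}\label{L:rad}
For $t,s\in[0,4]$ and $R>0$,
\begin{gather}
\|g_N(t)\|_{[R]}+N^{-2}\|\partial_tg_N(t)\|_{[R]}\lesssim N^{-\nu}(1+NR)^{-m},\label{gN}\\
\|v(t)\|_{L^\infty}\lesssim1,\qquad\|v(t)-v(s)\|_{L^\infty}\lesssim|t-s|^{\nu/2},\qquad\|w(t)\|_{L^\infty}\lesssim\|w\|_X+\eta.\label{Holder}
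\end{gather}
\end{Lem}

\begin{proof}
For $N<8$, \eqref{gN} follows from the $L^2$ bound. Let $N\ge8$. The symbol of $P_Nv\mapsto g_N$ is a Schwartz function of $\tau_N(\sigma-|\xi|^2)$. By \eqref{nonres}, replacing $v$ by $\tilde Q_Nv$ changes $g_N$ by $O(N^{-J})$ in $L^\infty L^2$. For $N/4\le n\le4N$ we have $P_N=P_NP_{\le8n}$, and $\omega_n\lesssim1$ on $[\tau_N,\infty)$. So the bound for $g_N$ follows from the $X$-norm, (W3) and (W4) when $R\ge4/N$, and then from \eqref{Bern} for smaller $R$. The function $\partial_tg_N-i\Delta g_N$ has the same form as $g_N$, with $-\tau_N^{-1}\varphi'$ in place of $\varphi$. This proves \eqref{gN}.

By \eqref{local} and \eqref{gN}, $\|P_Nv(t)\|_{L^\infty}\lesssim N^{-\nu}$. The same argument applies to $w$ and gives the last bound in \eqref{Holder}. The equation gives $\|P_{\le N}(v(t)-v(s))\|_{L^\infty}\lesssim N^{2-\nu}|t-s|+|t-s|^\delta$. Taking $N\sim|t-s|^{-1/2}$ yields the H\"older estimate.
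\end{proof}

\begin{Lem}\label{L:mult}
Let $V=F_z(v)$. There is $\theta'\in(\frac12,1)$ such that, for $t\in[0,4]$, $R>0$ and $x,y\in\R^d$,
\[
\fint_{B(x,R)}|\Delta v(t)|\lesssim R^{-2},\qquad\|V(t,\cdot+y)-V(t)\|_{[R]}\lesssim(|y|/R)^{\theta'}.
\]
\end{Lem}

\begin{proof}
Put $\|f\|_{\mathcal M}=\sup_{x,R}R^2\fint_{B(x,R)}|f|$ and $S=\sup_{0\le t\le4}\|\Delta v(t)\|_{\mathcal M}$. Then $S<\infty$, since $\Delta v\in L^2\cap L^\infty$ and $d\ge4$. Lemma \ref{L:LV} gives
\begin{equation}\label{LVM}
\big\||v|^{b-1}|\nabla v|^2\big\|_{\mathcal M}\lesssim_bS+1\qquad(0<b<1).
\end{equation}
With $b=\beta$ we get $\|\Delta F(v)\|_{\mathcal M}\lesssim S+1$. Since $m\ge2$, \eqref{gN} gives $\|\Delta g_N\|_{\mathcal M}\lesssim N^{-\nu}$. Hence \eqref{local} yields $S\lesssim1+\eta S$, so that $S\lesssim1$.

Choose $\beta'\in(\frac12,2\beta)$ and put $Z=|v|^{\beta'-1}v$. By \eqref{LVM} with $b=2\beta'-1$, we have $Z\in H^1_{\rm loc}$ and $\|\nabla Z\|_{[R]}\lesssim1/R$. By \eqref{DF}, $|V(x)-V(x')|\lesssim|Z(x)-Z(x')|^{\beta/\beta'}$. Jensen's inequality gives the claim with $\theta'=\beta/\beta'$.
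\end{proof}

\subsection{Sparseness of moving zeros}

Fix $0<T\le1$, and let $C_0$ be the absolute constant that appears in Section \ref{ss:time}. Put $t_*=T/2$ and
\[
r(x)=\sup_{t_*\le t\le4T}|v(t,x)-v(t_*,x)|,\qquad E=\{x\,;\,r(x)>0,\ |v(t_*,x)|\le C_0r(x)\}.
\]
In this subsection $\ell,\ell',\Lambda$ range over $\mathbb L=\{2^j\sqrt T\,;\,j=0,1,2,\dots\}$.

\begin{Prop}\label{P:zeros}
There are functions $H_\ell$ on $\R^d$ such that $0\le H_\ell\lesssim\ell^\nu$,
\[
r1_E\lesssim\sup_\ell(\sqrt T/\ell)^{2-2\kappa}H_\ell,
\]
and, for all $R>0$,
\[
\|H_\ell\|_{[R]}\lesssim\Big(\frac{\sqrt T}\ell\Big)^{\frac12-\kappa}\ell^\nu\Big(\frac\ell R\Big)^m,\qquad
\|H_\ell^\beta\|_{[R]}\lesssim\Big(\frac{\sqrt T}\ell\Big)^{\frac12-\kappa}\ell^{\nu\beta}\Big(\frac\ell R\Big)^{\frac12}.
\]
\end{Prop}

We first approximate $v$ by polynomials near a point $x$, which we move to the origin. For $\rho>0$ let $I_\rho=[t_*,\min(4,4T+\rho^2)]$ and
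\[
[f]_\rho=\sup_{t\in I_\rho}\fint_{B(0,\rho)}|f(t,y)|\,dy,\qquad\tn f_\ell=\sup_{\rho>0}(1+\rho/\ell)^{-4}[f]_\rho.
\]
Letting $\rho\to0$ shows that $|f(t,0)|\le\tn f_\ell$ for continuous $f$ and $t_*\le t\le4T$. We measure the radiation near $x$ by
\[
\gamma_\ell(x)=\sum_{\ell'\ge\ell}(\ell/\ell')^4\sum_{N\ge1/\ell'}[g_N]_{\ell'},\qquad\bar\gamma_\ell=\sum_{\ell'\le\ell}\gamma_{\ell'}.
\]
In the term $\ell'=\sqrt T$, the quantity $[g_N]_{\ell'}$ is to be replaced by $\sup_{\rho\le\sqrt T}[g_N]_\rho$.

\begin{Lem}\label{L:poly}
Let $f$ be either $v$ or its even part $v^e(t,y)=\frac12(v(t,y)+v(t,-y))$. Let $f_\ell=\sum_{N<1/\ell}P_Nf$, let $p_\ell$ be the cubic Taylor polynomial of $f_\ell(t_*)$ at the origin, and put $\mathbf p_\ell=p_\ell+i(t-t_*)\Delta p_\ell$. Then
\[
\tn{f-\mathbf p_\ell}_\ell+\sup_{|y|\le3\ell}|f_\ell(t_*,y)-p_\ell(y)|\lesssim\mathcal E:=\eta\tn f_\ell+\bar\gamma_\ell.
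\]
\end{Lem}

\begin{proof}
As $F$ is odd and Lipschitz, $|F(z)+F(z')|\lesssim|z+z'|$. So in both cases
\begin{equation}\label{lineq}
|(i\partial_t+\Delta)f|\lesssim\eta|a||f|.
\end{equation}
If $f=v^e$, we replace $g_N$ and $L_N$ by their even parts, which does not increase $[g_N]_\rho$.

A kernel with $|k(y)|\le\varrho^{-d}\J{y/\varrho}^{-d-10}$ satisfies
\begin{equation}\label{conv}
\fint_{B(0,\rho)}|k*\phi|\lesssim\sum_{j\ge0}2^{-10j}\fint_{B(0,\rho+2^j\varrho)}|\phi|.
\end{equation}
We apply this to $L_N$ with $\varrho=2N^{\kappa-1}$. Since $2\tau_N\le\varrho^2$, the times which enter $[L_N]_\rho$ lie in $I_{\rho+\varrho}$. Hence
\begin{equation}\label{LN}
[L_N]_\rho\lesssim\eta N^{-\delta}\big(1+(\rho+1/N)/\ell\big)^4\tn f_\ell.
\end{equation}
If $N\le T^{-1/2}$ and $\phi$ has spatial frequencies $|\xi|\le2N$, a reproducing kernel gives
\begin{equation}\label{cN}
c_N(\phi):=\sum_{j\le4}N^{-j}\sup_{I_{1/N}\times B(0,3/N)}|\nabla^j\phi|\lesssim\sum_{\ell'\ge1/N}(N\ell')^{-10}[\phi]_{\ell'}.
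\end{equation}
We claim that, for $\rho\le\ell\le\Lambda$,
\begin{equation}\label{three}
\sum_{N<1/\ell}(N\ell)^4c_N(P_Nf)\lesssim\mathcal E,\qquad[f-f_\Lambda]_\Lambda\lesssim(\Lambda/\ell)^4\mathcal E,\qquad[f-f_\ell]_\rho\lesssim\mathcal E.
\end{equation}
In all three bounds the terms $L_N$ are summed by \eqref{LN} and \eqref{cN}. In the first two, the terms $g_N$ are bounded by \eqref{cN} and the definition of $\gamma_\ell$. For the third, let $\ell'$ be the least element of $\mathbb L$ with $\ell'\ge\rho$. The frequencies $N\ge1/\ell'$ contribute $O(\gamma_{\ell'})$. For $1/\ell\le N<1/\ell'$ we have $[g_N]_\rho\le c_N(g_N)\lesssim\gamma_{\ell_N}$, where $\ell_N\le\ell$ is the least element of $\mathbb L$ with $\ell_N\ge1/N$. These terms sum to $O(\bar\gamma_\ell)$.

By the first bound in \eqref{three}, $|\nabla^4f_\Lambda|\lesssim\ell^{-4}\mathcal E$ on $I_\Lambda\times B(0,3\Lambda)$. So $q=f_\Lambda-\mathbf p_\Lambda$ satisfies
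\begin{equation}\label{q}
|\nabla^jq|\lesssim\Lambda^{4-j}\ell^{-4}\mathcal E\quad\text{on }B(0,3\Lambda)
\end{equation}
for $j\le4$ at $t=t_*$, and for $j=4$ on all of $I_\Lambda$. In particular, the second term in the lemma is $O(\mathcal E)$. The polynomial $\mathbf p_\Lambda$ solves the free equation. By \eqref{lineq}, it follows that on $I_\Lambda\times B(0,3\Lambda)$
\[
|\partial_t\nabla^jq|\lesssim|\nabla^{j+2}q|+\eta|a(t)|\Lambda^{-j}(\Lambda/\ell)^4\tn f_\ell.
\]
We integrate in time, first for $j=2$ and then for $j=0$. Since $|I_\Lambda|\lesssim\Lambda^2$, this gives \eqref{q} with $j=0$ on all of $I_\Lambda$. On the same set,
\[
|\mathbf p_\Lambda-\mathbf p_\ell|\lesssim\sum_{1/\Lambda\le N<1/\ell}(N\Lambda)^3c_N(P_Nf)\lesssim(\Lambda/\ell)^4\mathcal E.
\]
Given $\rho>0$, take the least $\Lambda\ge\max(\rho,\ell)$. The last two bounds in \eqref{three} now give $[f-\mathbf p_\ell]_\rho\lesssim(\Lambda/\ell)^4\mathcal E$.
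\end{proof}

\begin{proof}[Proof of Proposition \ref{P:zeros}]
\emph{Step 1: the even part vanishes quadratically.} Let $x\in E$ be the origin. Put $v_*=|v(t_*,0)|$ and $\Theta_\ell=\tn{v^e-v(t_*,0)}_\ell$, so that $r\le\Theta_\ell\le2\tn v_\ell$. For $f=v^e$ the polynomial $p_\ell$ is even, so $p_\ell-p_\ell(0)$ is a quadratic form. Therefore
\[
\tn{\mathbf p_\ell-p_\ell(0)}_{\ell/K}\lesssim K^{-2}\tn{\mathbf p_\ell-p_\ell(0)}_\ell\qquad(K\ge1,\ \ell/K\in\mathbb L).
\]
Lemma \ref{L:poly} also gives $|p_\ell(0)-v(t_*,0)|\lesssim\mathcal E$. Hence
\[
\Theta_{\ell/K}\le C_1K^{-2}\Theta_\ell+C_1K^4(\eta\Theta_\ell+\eta v_*+\bar\gamma_\ell).
\]
Fix a power $K$ of two with $K^\kappa\ge2C_1+C_d$, and let $\eta\le K^{-6}$. The total coefficient of $\Theta_\ell$ is then at most $K^{\kappa-2}$. Iterate down to a scale below $K\sqrt T$. The terms $\eta v_*\le\eta C_0r$ can be absorbed, and we obtain
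\begin{equation}\label{iter}
r\lesssim(\sqrt T/\ell)^{2-\kappa}\tn v_\ell+\sum_{\ell'\le\ell}(\sqrt T/\ell')^{2-\kappa}\gamma_{\ell'}.
\end{equation}

Let $\ell(x)$ be the least $\ell$ with $\gamma_\ell\ge c_1r(\ell/\sqrt T)^{2-2\kappa}$, where $c_1$ is a small constant. For $\ell<\ell(x)$ the sum in \eqref{iter} can be absorbed, so $\tn v_\ell\gtrsim r(\ell/\sqrt T)^{2-\kappa}$. As $v$ is bounded, $\ell(x)$ is finite. Moreover,
\begin{equation}\label{rel}
v_*+\bar\gamma_\ell\lesssim(\sqrt T/\ell)^\kappa\tn v_\ell\qquad(\ell<\ell(x)).
\end{equation}
Put $E_\ell=\{x\in E\,;\,\ell(x)=\ell\}$ and $H_\ell=\gamma_\ell1_{E_\ell}$. The bound for $r1_E$ holds by definition.

\emph{Step 2: covering $E_\ell$.} Let $K_1$ be a large constant, and let $\mathcal Q$ be a cube of side $\ell'$ with $K_1\sqrt T\le\ell'<\ell$. Put $\phi=v_{\ell'}(t_*)$. For $x\in E_\ell\cap\mathcal Q$ let $p^x$ be the cubic Taylor polynomial of $\phi$ at $x$. We have $\mathcal Q\subset B(x,3\ell')$. Lemma \ref{L:poly} with $f=v$ and \eqref{rel} show first that $0<\tn v_{\ell'}\lesssim\sup_{\mathcal Q}|p^x|$, and then that
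\[
\sup_{\mathcal Q}|\phi-p^x|+|\phi(x)|\lesssim(\eta+K_1^{-\kappa})\sup_{\mathcal Q}|p^x|.
\]
In particular, $\sup_{\mathcal Q}|p^x|\sim\sup_{\mathcal Q}|\phi|$ for all such $x$. For large $K_1$ and small $\eta$, it follows that $|p^x(x')|\le\eta_K\sup_{\mathcal Q}|p^x|$ for all $x,x'\in E_\ell\cap\mathcal Q$. By Lemma \ref{L:count}, $E_\ell$ meets at most $K^{d-1+\kappa}$ of the subcubes of side $\ell'/K$. Iterating down to the scale $K_1\sqrt T$, we find
\begin{equation}\label{sparse}
\|1_{E_\ell}\|_{[R]}\lesssim(\ell/\sqrt T)^\kappa(\sqrt T/R)^{1/2}\qquad(0<R\le\ell).
\end{equation}

\emph{Step 3: the size of $\gamma_\ell$.} Let $N\ge1/\ell'$. By \eqref{gN} and the Sobolev inequality in time,
\[
\Big\|\sup_{I_{\ell'}}|g_N|\Big\|_{[R]}\lesssim N^{-\nu}\min\big(1,\ N\ell'(NR)^{-m}\big).
\]
As a function of $x$, $[g_N]_{\ell'}$ is bounded by the maximal function of $\sup_{I_{\ell'}}|g_N|$ over balls of radius at most $\ell'$. This maximal operator is bounded in $\|\cdot\|_{[R]}$ for $R\ge\ell'$. Summing in $N$, and using the $L^\infty$ bound when $R\le\ell'$, we see that the inner sum in $\gamma_\ell$ has norm $O(\ell'^\nu(1+R/\ell')^{-m})$. Since $m+\nu<4$,
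\[
\|\gamma_\ell\|_{[R]}\lesssim\ell^\nu(1+R/\ell)^{-m},\qquad\gamma_\ell\lesssim\ell^\nu.
\]
For $R\le\ell$, the asserted bounds follow from \eqref{sparse}. Let $R\ge\ell$. If $\ell>\sqrt T$, then $\gamma_\ell(x)\sim\gamma_\ell(x')$ for $|x-x'|\le\ell$. Hence \eqref{sparse} with radius $\ell$ gives
\[
\|H_\ell^b\|_{[R]}\lesssim(\sqrt T/\ell)^{1/2-\kappa}\|\gamma_\ell\|_{[R]}^b\qquad(b=1,\beta).
\]
This inequality is trivial if $\ell=\sqrt T$. As $\beta m\ge\frac12$, the proof is complete.
\end{proof}

\subsection{Key estimates}\label{ss:time}

From now on $N$ is larger than a constant $N_*$. We call a function \emph{negligible} if its $L^2_x$-norm is $O(N^{-10})$, uniformly in the times considered. By (W4), such functions are harmless in all estimates below. Define the remainders $S^\pm$ by
\begin{equation}\label{para}
Q_N^\pm G=\eta a\big(F_z(v)Q_N^\pm v+F_{\bar z}(v)\overline{Q_N^\mp v}\big)+S^\pm.
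\end{equation}

\begin{Lem}\label{L:key}
Let $T\le1$ and $M:=N\sqrt T\ge\frac12N^{\kappa/4}$. On $[T,2T]\times\R^d$,
\[
|S^\pm|\lesssim\eta T^{-1}\sum_jA_jB_j+\eta\cdot(\text{negligible}),
\]
where the functions $A_j,B_j\ge0$ have the following properties. There are numbers $\mu_j\in[1,M]$ and $\epsilon_j>0$ with $\sum_j\epsilon_j\la N^{-\nu c_0}$ such that, for $R\ge1/N$,
\begin{enumerate}
\item[(a)] $\|A_j\|_{[T,R]}\le\epsilon_j\mu_j^{2\iota}\omega_N(T)W_N(R,T)$;
\item[(b)] $B_j\la1$ and $\|B_j(t)\|_{[R]}\la(NR)^{-1/2}+M^{-1}$;
\item[(c)] if $\mu_j>1$, then $\|B_j\|_{[T,R]}\la\mu_j^{-1}(NR)^{-1/2}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We work at a fixed point $x$, which we omit from the notation. Let $f(s)=v(s,x)$ on $[T/2,4T]$, extended continuously by constants to $\R$. Choose a dyadic $N_0\sim N^{1-\kappa^2}$, and put $h=N^{\kappa^2-2}$ and $f_0=Q_{\le N_0}f$. In the chain $N^{-2}\ll h\ll N_0^{-2}\ll T$, each ratio is at least a positive power of $N$.

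Let $n>N_0$ and $s\in[2T/3,3T]$. Since $n^2T\gtrsim n^{\kappa/4}$, we have $\|Q_nf(s)-Q_nv(s)\|_{L^2_x}\lesssim n^{-J}$, and the same holds for $Q_n^\pm$. Together with \eqref{Holder}, this gives
\begin{equation}\label{Qnf}
|Q_nf|\lesssim n^{-\nu},\qquad\|Q_nf(s)\|_{[R]}\lesssim\omega_n(T)W_n(R,T)\quad(R>0).
\end{equation}
The first bound holds for all times, and it implies the second when $nR\le1$. We also put
\[
\mathfrak m=N^2\int_{T/2}^{4T}|f|\,ds+|f(T/2)|+|f(4T)|.
\]
Then $\|\mathfrak m\|_{L^2_x}\lesssim N^2$ and
\begin{equation}\label{smooth}
|\partial_s^kQ_{\le n}f|\lesssim_kn^{2k}\mathfrak m\qquad(n\le N).
\end{equation}

Let $k_N$ be the kernel of $Q_N^\pm$ multiplied by $\chi(2s/h)$. Up to a negligible error, $\eta^{-1}Q_N^\pm G=k_N*(aF(f))$ on $[T,2T]$. We split $F(f)=(F(f)-F(f_0))+F(f_0)$.

\emph{Step 1: the linear part.} On $[T/2,4T]$ we have $|f'|\le|\Delta v|+CT^{-1}|f|$. For $|s-t|\le h$, Gronwall's inequality gives
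\[
|f(s)-f(t)|+|f_0(s)-f(t)|\lesssim\sup_{s'}\frac{|f(s')-f(t)|}{\J{N_0^2(s'-t)}^2}\lesssim\frac{|f(t)|}{N_0^2T}+D(t),
\]
where $D(t)=\int_{T/2}^{4T}\J{N_0^2(s-t)}^{-2}|\Delta v(s)|\,ds$. By \eqref{Holder}, the left side is also $O(N_0^{-\nu})$. Hence \eqref{symb} and \eqref{DF} give
\[
\big|a(s)\big(F(f(s))-F(f_0(s))\big)-a(t)DF(f(t))(f-f_0)(s)\big|\lesssim T^{-1}\Omega(t)|(f-f_0)(s)|,
\]
where
\[
\Omega=\frac{T^\delta}{N_0^2T}+\min(D,N_0^{-\nu})^\beta\la N^{-\nu c_0}\big(M^{-1}+\min(D,1)^{1/4}\big).
\]
Here we used $T^\delta=N^{-2\delta}M^{2\delta}\le N^{-2\delta}M$. Since $Q_N^\pm f_0=Q_N^\pm\bar f_0=0$, the convolution of the linear term with $k_N$ is the explicit term in \eqref{para}, up to a negligible error. What remains is one pair,
\[
A=N^{-\nu c_0}|k_N|*|f-f_0|,\qquad B=N^{\nu c_0}\Omega,\qquad\mu=1.
\]
Property (a) follows from \eqref{Qnf} and (W2), because $\omega_n\la\omega_N$ for $n>N_0$. Property (b) follows from Lemma \ref{L:mult}, which gives $\fint_{B(x,R)}D\lesssim(N_0R)^{-2}$.

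\emph{Step 2: reduction to times near a zero.} Put $b(t)=\max_{|s-t|\le h}|f_0'(s)|$ and
\[
\Gamma=\{t\in[T,2T]\,;\,|f_0(t)|\le2hb(t),\ b(t)>N^{-20}\mathfrak m\}.
\]
We claim that
\begin{equation}\label{near}
|k_N*(aF(f_0))(t)|\lesssim T^{-1}\big((hb(t))^{1+\beta}1_\Gamma(t)+N^{-20}\mathfrak m\big).
\end{equation}
This follows from the size of $F$ unless $|f_0(t)|>\max(2hb(t),N^{-20}\mathfrak m)$. In that case $|f_0|\sim|f_0(t)|$ on $[t-h,t+h]$. For an integer $J\ge20/\kappa^2$, \eqref{smooth} gives $h^J|\partial^Jf_0|\lesssim|f_0(t)|$. By interpolation, $h^k|\partial^kf_0|\lesssim|f_0(t)|$ on this interval for all $k\le J$. Then \eqref{symb} gives $h^k|\partial^k(aF(f_0))|\lesssim T^{-1}\mathfrak m$. The symbol of $Q_N^\pm$ vanishes for $|\sigma|\le N^2/4$, so $J$ integrations by parts gain $(N^2h)^{-J}\le N^{-20}$. This proves \eqref{near}. Its last term is negligible.

\emph{Step 3: these times are rare.} Let $N_1$ be the smaller of $N_0$ and the least dyadic number not below $N^{\kappa/2}T^{-1/2}$. For $N_1<n\le N_0$ put
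\[
f_n^*(t)=\int n^2\J{n^2(t-s)}^{-100/\kappa}|Q_nf(s)|\,ds.
\]
This function is constant, up to bounded factors, on intervals of length $n^{-2}$, and it dominates $|Q_nf|+n^{-2}|\partial_sQ_nf|$. For these $n$ we have $\omega_n(T)\le2$. So \eqref{Qnf} gives
\begin{equation}\label{star}
f_n^*\lesssim n^{-\nu},\qquad\|f_n^*(t)\|_{[R]}\lesssim W_n(R,T)\qquad(T\le t\le2T).
\end{equation}
For $t\in\Gamma$ let $n(t)$ be the largest $n\in(N_1,N_0]$ with $n^2f_n^*(t)\ge N^{-\kappa}b(t)$. If there is none, let $n(t)=N_1$. Put $\Gamma_n=\{t\in\Gamma\,;\,n(t)=n\}$. We claim that
\begin{equation}\label{rare}
|\Gamma_n\cap I|\la N^{-2}\quad\text{for every interval $I$ of length }n^{-2}.
\end{equation}

Since a factor $N^{\kappa^2}$ is allowed, we may shorten $I$ to length $N^{-\kappa^2}n^{-2}$, which is $\gtrsim h$. By \eqref{smooth}, there is a polynomial $q$ of bounded degree with $|(Q_{\le n}f-q)'|\le N^{-30}\mathfrak m$ on the $h$-neighborhood of $I$. For $t\in\Gamma_n\cap I$ choose $\hat t$ with $|\hat t-t|\le h$ and $|f_0'(\hat t)|=b(t)$. Then $|f_0(\hat t)|\le3hb(t)$. Since $N^{-20}\mathfrak m<b\lesssim N^2\mathfrak m$, the value $f_0'(\hat t)$ lies in one of $O(\log N)$ discs $\{|z-z_0|\le|z_0|/10\}$. Fix one of them.

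Let $g=f_0-Q_{\le n}f$. By the maximality of $n(t)$, any two points $t,t'$ assigned to this disc satisfy
\[
|g'(\hat t)|\lesssim N^{-\kappa}(\log N)|z_0|,\qquad|g(\hat t)-g(\hat t')|\lesssim N^{-\kappa}(\log N)|z_0||\hat t-\hat t'|.
\]
For the second bound, treat each $Q_{n'}f$ with $n<n'\le N_0$ by the mean value theorem if $|\hat t-\hat t'|\le n'^{-2}$, and by the triangle inequality otherwise. Thus $\hat t$ belongs to the set $\{|q'-z_0|\le|z_0|/5\}$, which is a union of $O(1)$ intervals. If $\hat t$ and $\hat t'$ lie in the same interval, then
\[
\tfrac12|z_0||\hat t-\hat t'|\le|f_0(\hat t)-f_0(\hat t')|\le7h|z_0|.
\]
Hence $|t-t'|\le16h$, and \eqref{rare} follows.

\emph{Step 4: the remaining pairs.} On $\Gamma_n$ with $n>N_1$ we have $hb\la(n/N)^2f_n^*$. On $\Gamma_{N_1}$ we have $b\le2|(Q_{\le N_1}f)'(\hat t)|\lesssim N_1^2r(x)$, so that $hb\la M^{-2}r(x)$. Moreover, if $t\in\Gamma$, then
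\[
|f(T/2)|\le|f_0(t)|+Cr(x)\le C(hN_0^2+1)r(x)\le C_0r(x)
\]
with an absolute constant $C_0$. So $x\in E$, and Proposition \ref{P:zeros} applies. It follows that
\[
(hb)^{1+\beta}1_\Gamma\la\sum(N\ell)^{-2-2\beta+3\kappa}H^{1+\beta},
\]
where the sum runs over the two families of triples
\[
(\ell,\mu,H)=(1/n,\,N/n,\,f_n^*1_{\Gamma_n})\quad(N_1<n\le N_0),\qquad(\ell,\mu,H)=(\ell,\,M,\,H_\ell1_{\Gamma_{N_1}})\quad(\ell\in\mathbb L).
\]
By \eqref{rare}, the indicator function gains a factor $\mu^{-1}$ in $\|\cdot\|_{[T,R]}$, up to $N^{C\kappa}$. We combine this with \eqref{star} for the first family and with Proposition \ref{P:zeros} for the second. Using (W2), (W3) and $\beta m\ge\frac12$, we obtain in both cases $H\lesssim\ell^\nu$ and
\begin{align*}
\|H\|_{[T,R]}&\la\mu^{2\iota-\frac12}(N\ell)^{\frac52+\nu+\kappa}W_N(R,T),\\
\|H(t)^\beta\|_{[R]}+\mu\|H^\beta\|_{[T,R]}&\la\mu^{\frac12}(N\ell)^\kappa\ell^{\nu\beta}(NR)^{-\frac12}.
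\end{align*}
Now take
\[
A=N^{C\kappa}\mu^{\frac12}(N\ell)^{-2-2\beta+4\kappa}\ell^{\nu\beta}H,\qquad B=\mu^{-\frac12}(N\ell)^{-\kappa}\ell^{-\nu\beta}H^\beta.
\]
Then (b) and (c) hold, and (a) holds with
\[
\epsilon\la(N\ell)^{-2c_0+\nu+5\kappa}\ell^{\nu\beta}\le N^{-\nu\beta}(N\ell)^{-c_0}.
\]
Since $N\ell\ge1$, these numbers sum to at most $CN^{C\kappa-\nu c_0}$.
\end{proof}

Next we estimate the nonresonant components. Write
\[
z_N=P_{\le8N}Q_N^+v,\qquad e_N^+=Q_N^+v-z_N,\qquad e_N^-=Q_N^-v.
\]

\begin{Lem}\label{L:ell}
Let $T\le4$ be a power of two with $M^2=N^2T\ge\frac12N^{\kappa/2}$, and let $R\ge1/N$. Then
\[
M\|e_N^\pm\|_{[T,R]}+\sup_{T\le t\le2T}\|e_N^\pm(t)\|_{[R]}\la\eta N^{-\nu c_0}\omega_N(T)W_N(R,T).
\]
\end{Lem}

\begin{proof}
By \eqref{para}, Lemma \ref{L:key} and $T^\delta\le N^{-2\delta}M$,
\[
\|Q_N^\pm G\|_{[T',R]}\la\eta T^{-1}MN^{-\nu c_0}\omega_N(T)W_N(R,T)\qquad(T'=T/2,\,T,\,2T).
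\]
When $T'\ge2$, this holds because $\eta^{-1}Q_N^\pm G$ is negligible for $t\ge2$. On the spectrum of $e_N^\pm$ we have $|\sigma|\sim N^2$ and $|\sigma-|\xi|^2|\gtrsim N^2+|\xi|^2$. Dividing by the symbol of the equation, we get
\[
e_N^\pm=N^dk(N^2t,Nx)*Q_N^\pm G,\qquad|k(t,x)|\lesssim\J t^{-J}|x|^{2-d}\J x^{-J}.
\]
Times outside $[T/2,4T]$ contribute $\eta$ times a negligible function. The kernel has norm $O(N^{-2})$ in $L^1_{t,x}$ and $O(N^{-1})$ in $L^1_xL^2_t$. The first bound follows from Minkowski's inequality, and the second from the Cauchy--Schwarz inequality in time.
\end{proof}

\subsection{Proof of Proposition \ref{P:key}}\label{ss:key}

By \eqref{Holder}, it suffices to show $\|w\|_X\lesssim\eta$. If $N^2t\le N^{\kappa/2}$, then $\omega_N(t)\ge N^{10}$. In this case, and also for $N\le N_*$, the required bound follows from (W4). We therefore assume $N>N_*$ and $N^2t\ge N^{\kappa/2}$.

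The functions $e_N^\pm$ are the same for $w$ as for $v$, and Lemma \ref{L:ell} bounds them. Since $t_1=t$ is allowed, it remains to estimate
\begin{equation}\label{Duh}
U(t_1-t)P_{\le8N}Q_N^+w(t)=i\int_t^\infty U(t_1-s)P_{\le8N}Q_N^+G(s)\,ds+U(t_1)P_Nw_\infty,
\end{equation}
where $w_\infty=-i\int_1^\infty U(-s)G(s)\,ds$. We must show that both terms have $L^2$-norm $O(\eta\mathcal W)$ on every ball of radius $R\ge1/N$, where
\[
\mathcal W=\omega_N(t)R^{d/2}W_N(R,t).
\]
We may assume that the ball is centered at the origin. For $d\le7$ the argument below is translation invariant. For $d=8$ we use (W1) and the fact that a radial function satisfies
\[
\|f\|_{L^2(B(x,R))}\lesssim(R/R')^{7/2}\|f\|_{L^2(B(0,R'))},\qquad R'=R+|x|.
\]
We test against $\phi$ as in Lemma \ref{L:wave}, taking $\phi$ radial if $d=8$.

\subsubsection{The Duhamel term}

Let $\psi(s)=U(s-t_1)P_{\le8N}\phi$. We estimate $\int_t^\infty(Q_N^+G,\psi)\,ds$. The part $s\ge2$ is $O(\eta N^{-10})$. For the other times $|s-t_1|\lesssim s$. By \eqref{para},
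\[
Q_N^+G=\eta aVz_N+S',\qquad S'=S^++\eta a\big(F_z(v)e_N^++F_{\bar z}(v)\overline{e_N^-}\big).
\]

For the first term, write $(Vz_N,\psi)=(U(t_1-s)z_N(s),\phi')$ with $\phi'=U(t_1-s)P_{\le16N}(\bar V\psi)$. Split $\R^d$ into $B(0,R)$ and dyadic shells of radii $R'\ge R$. Lemma \ref{L:wave}(iv), Lemma \ref{L:mult} and (W1) give
\[
|(Vz_N,\psi)|\lesssim\mathcal W\sum_{R'\ge R}\Big((R/R')^{\theta'-\theta}+(NR')^{-2}(R'/R)\Big)\lesssim\mathcal W.
\]
Since $\|a\|_{L^1}\lesssim1$, this term contributes $O(\eta\mathcal W)$.

By Lemma \ref{L:ell}, $S'$ satisfies the conclusion of Lemma \ref{L:key}, with the additional pair $A=M(|e_N^+|+|e_N^-|)$, $B=M^{-1}$, $\mu=1$. Cover $[t,2]$ by the $O((\log N)^2)$ sets
\[
I=\{s\in[T,2T]\,;\,\tau\le N^{-2}+|s-t_1|<2\tau\},
\]
where $T\in[t/2,1]$ and $\tau\lesssim T$ are powers of two. On $I$, the parameters of Lemma \ref{L:wave} are comparable to $R_\tau$ and $\rho=R_\tau/(NR)$. By Lemma \ref{L:wave}(i), we may restrict the integration to $|x|\le R':=N^\kappa R_\tau$. We have $N\rho\lesssim M^2$, and (W1) gives
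\begin{equation}\label{grow}
\omega_N(T)R'^{d/2}W_N(R',T)\la(N\rho)^{1/2}\mathcal W.
\end{equation}

Suppose first that $d\le7$ or $\mu_j=1$. Lemma \ref{L:wave}(ii) and (b) give $\|B_j\psi\|_{L^2_x}\la(N\rho)^{-1/2}$. By (a) and \eqref{grow},
\[
T^{-1}\int_I\int_{|x|\le R'}A_jB_j|\psi|\la R'^{d/2}\|A_j\|_{[T,R']}(N\rho)^{-1/2}\la\epsilon_j\mathcal W.
\]
Suppose next that $d=8$ and $\mu_j>1$. We use Lemma \ref{L:wave}(iii) on the regions $|x|+1/N\sim R''$, for dyadic $R''$ with $1/N\le R''\lesssim R'$. The factors $\mu_j$ in (a) and (c) cancel. So the same integral is bounded by a constant times
\[
\sum_{R''}\rho^{-\frac12}R''^{\frac92}\|A_j\|_{[T,R'']}\|B_j\|_{[T,R'']}\la\epsilon_j(N\rho)^{-\frac12}\omega_N(T)\sum_{R''}R''^4W_N(R'',T)\la\epsilon_j\mathcal W.
\]
Summing over $j$ and $I$, we find that $S'$ contributes $O(\eta N^{C\kappa-\nu c_0}\mathcal W)$. This is $O(\eta\mathcal W)$ by the choice of $\kappa$.

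\subsubsection{The contribution of the initial time}

Let $y=(1-\tilde Q_N)P_Nv$. By \eqref{nonres}, $y$ is obtained from $(1-\tilde Q_N)P_NG$ by dividing by $\sigma-|\xi|^2$. Thus
\[
\hat y(t,\xi)=\int k(s,\xi)\widehat{P_NG}(t+s,\xi)\,ds,\qquad|k(s,\xi)|\lesssim\J{N^2s}^{-J},\qquad\int k(s,\xi)\,ds=-|\xi|^{-2}.
\]
In particular, $y(t)\to0$ in $L^2$ as $t\to\infty$. The Duhamel formula for $y$ then gives
\[
P_Nw_\infty=-iP_N\sum_{N/4\le n\le4N}\int_1^\infty U(-s)P_{\le8n}Q_n^+G(s)\,ds-U(-1)y(1).
\]
The sum is covered by the estimate of the Duhamel term with $t=1$. It remains to treat $U(t_1-1)y(1)$.

Let $|s|\le\frac12$ and $q=v(1+s)-v_1$. The Duhamel formula gives $\|q\|_{H^1}\lesssim|s|$. We have $F(v_1+q)-F(v_1)=DF(v_1)q+O(|q|^{5/4})$. The function $DF(v_1)$ is H\"older continuous of order $\frac14$, and $H^1\subset L^{5/2}$. Therefore
\[
\|P_N(G(1+s)-G(1))\|_{L^2}\lesssim\eta(|s|N^{-1/4}+|s|^{5/4}),
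\]
and so
\[
\|y(1)-\eta a(1)\Delta^{-1}P_NF(v_1)\|_{L^2}\lesssim\eta N^{-17/4}.
\]
This error is acceptable by (W4). If $d=4$, so is the main term, since $\|\Delta^{-1}P_NF(v_1)\|_{L^2}\lesssim N^{-3}$.

Let $d\ge5$ and put $F_1(z)=\chi(N^{1/4}|z|)F(z)$. The derivatives of $F-F_1$ of order at most three are $O(N^{1/2})$. Hence $\|\Delta^{-1}P_N(F-F_1)(v_1)\|_{L^2}\lesssim N^{-9/2}$, which is acceptable. Next,
\[
|\Delta F_1(v_1)|\lesssim N^{-\beta/8}H,\qquad H=|\Delta v_1|+|v_1|^{\beta/2-1}|\nabla v_1|^2.
\]
The functions $\nabla v_1$ and $\Delta v_1$ are bounded in $L^1\cap L^\infty$. Apply Lemma \ref{L:LV} and integrate by parts once in its last term. This gives $\int_{B(x,\varrho)}H\lesssim\min(\varrho^{d-1},1)$ for all $x$ and $\varrho$. Now use Lemma \ref{L:wave}(i) and (ii) with $\Pi=N^4\Delta^{-2}P_N$, $\tau=1-t_1$ and $R'=N^\kappa R_\tau$. We get
\[
\int H|\psi|\lesssim\Big(\int_{|x|\le R'}H\Big)^{1/2}\|H^{1/2}\|_{[\rho]}+N^{-10}\lesssim(R'/\rho)^{1/2}\la(NR)^{1/2}.
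\]
Consequently, since $\nu<\beta/8$,
\[
|(U(t_1-1)\Delta^{-1}P_NF_1(v_1),\phi)|=N^{-4}|(\Delta F_1(v_1),\psi)|\lesssim N^{C\kappa-4-\beta/8}(NR)^{1/2}\lesssim\mathcal W.
\]
This completes the proof of Proposition \ref{P:key}.\qed

\subsection{Proof of Theorem \ref{T1}}

\emph{Global solutions of \eqref{eq}.} By (W4), $\|v\|_X\lesssim\|v\|_{L^\infty L^2}+\|\partial_t^3v\|_{L^\infty L^2}$. So there is $\ep_1\in(0,1]$ such that $\|v_1\|_{H^{10,10}}\le\ep_1$ implies
\[
\|U(t-1)v_1\|_X+\|U(t-1)v_1\|_{L^\infty_{t,x}}\le\tfrac14.
\]
Fix $\eta_1>0$ so small that, for $\eta\le\eta_1$, Proposition \ref{P:key} applies and its bound is at most $\frac14$. For fixed $a$, $F$ and $v_1$, consider the set of $\eta\in[0,\eta_1]$ for which \eqref{eq} has a solution in $C(\R;H^{10})$ with $\|v\|_X\le\frac12$.

This set contains $0$. It is open, by the local theory in $H^{10}$ and Proposition \ref{P:key}. It is also closed. Indeed, these solutions satisfy $|v|\le\frac12$ on $[0,4]\times\R^d$, so the Moser and Gronwall inequalities bound them in $H^{10}$. (This last bound depends on $a$ and $F$.) Hence the set is all of $[0,\eta_1]$.

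\emph{Removal of the regularization.} We may assume $\ep>0$. Write $e^{i|x|^2/4}\bar u_0=C_2\ep v_1$, with $C_2$ so large that $\|v_1\|_{H^{10,10}}\le\ep_1$. Let $\eta=|\lambda|(C_2\ep)^\alpha$, which is at most $\eta_1$ if $\ep_0$ is small. The functions
\[
F_j(z)=\chi(|z|/2)(1-\chi(j|z|))|z|^\alpha z,\qquad a_j(t)=\frac{\bar\lambda}{|\lambda|}t^{d\alpha/2-2}(1-\chi(jt))\chi(t^2)1_{t>0}
\]
satisfy \eqref{symb} uniformly in $j$. The corresponding solutions $v^{(j)}$ obey $|v^{(j)}|\le\frac12$ and $|v^{(j)}-U(t-1)v_1|\le C\eta$ for $0\le t\le1$. The sequence $a_j$ converges in $L^1(0,1)$, and $|F_j(z)-|z|^\alpha z|\le(2/j)^\alpha|z|$ for $|z|\le2$. By Gronwall's inequality, $v^{(j)}$ converges in $C([0,1];L^2)$ to some $v$. The limit obeys the same pointwise bounds, and $C_2\ep v$ solves \eqref{PC}. By \eqref{transform}, we obtain a solution $u$ of \eqref{NLS} which satisfies \eqref{decay} for $t\ge0$. For $t\le0$, apply this to $\bar u(-t)$, which solves \eqref{NLS} with $\bar\lambda$ in place of $\lambda$.

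\emph{Scattering.} We now have $\|u(t)\|_{L^\infty}\lesssim\ep\J t^{-d/2}$. For $Y=1$, $\nabla$ or $x+2it\nabla$, one has $|Y(|u|^\alpha u)|\lesssim|u|^\alpha|Yu|$. The standard persistence argument \cite{Ca} and $d\alpha>2$ give $\|Yu(t)\|_{L^2}\lesssim\ep$. Therefore
\[
\|\partial_t(U(-t)u(t))\|_{H^{1,1}}\lesssim\ep^{1+\alpha}\J t^{-d\alpha/2},
\]
and integration in time completes the proof.\qed

\section{Proof of Theorem \ref{T2}}\label{S4}

In this section $F(z)=|z|^\alpha z$. Note that $\alpha<1$. Consider the radial free wave
\[
\phi(s)=U(s)\big[(|x|^2-1)^2e^{-|x|^2}\big].
\]

\subsection{Reduction to the first Picard iterate}

Suppose that $\ep_0$ and $C$ exist. For $0<T<1$ and small $\epsilon$, let $v^\epsilon$ solve \eqref{PC} with $v^\epsilon(1)=\epsilon\phi(1-T)$. The functions $\phi(1-T)$ form a bounded set in the Schwartz space. So \eqref{decay} gives
\[
\|v^\epsilon(t)-\epsilon\phi(t-T)\|_{L^\infty}\lesssim\epsilon^{1+\alpha}
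\]
uniformly in $t$ and $T$. By Gronwall's inequality, $v^\epsilon$ extends continuously in $L^2$ to $t=0$, and $v^\epsilon/\epsilon\to\phi(\cdot-T)$ in $C([0,1];L^2)$ as $\epsilon\to0$. Hence $\epsilon^{-1-\alpha}(v^\epsilon(0)-\epsilon\phi(-T))$ converges in $L^2$ to $i\bar\lambda\Phi_T$, where
\[
\Phi_T=\int_0^1s^{d\alpha/2-2}U(-s)F(\phi(s-T))\,ds.
\]
It follows that $\sup_T\|\Phi_T\|_{L^\infty}<\infty$. We shall contradict this by showing that $\Phi_T$ is continuous and that $|\Phi_T(0)|\to\infty$ as $T\to0$.

\subsection{Localization near the zero}

Let $r=|x|$. The function $\phi(s)e^{r^2/(1+4is)}$ is a quadratic polynomial in $r^2$ whose coefficients are smooth in $s$. Near $(s,r)=(0,1)$,
\[
\phi=4e^{-1}\big((r-1)^2+2is\big)+O(|r-1|^3+|s||r-1|+s^2).
\]
So there is a small $s_0>0$ such that, for $|s|\le2s_0$, the modulus of this polynomial is comparable to $(r^2-1)^2+|s|$. Let $T\ll s_0$, and let $\zeta\in C_c^\infty((\frac12,2))$ equal one near $1$. We insert into the source in $\Phi_T$ the partition of unity
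\[
(1-\chi(\tfrac s{s_0}))+\chi(\tfrac s{s_0})(1-\zeta(r))+\chi(\tfrac s{s_0})\zeta(r)(1-\zeta(\tfrac sT))+\zeta(r)\zeta(\tfrac sT).
\]
The first part is continuous and $O(1)$ by the dispersive estimate. So is the second, because $(1-\zeta(r))F(\phi)$ is bounded in the Schwartz space. The last two parts are continuous, since their sources are smooth in $x$ for $s\le T/2$ and integrable in $x$ for $s\ge T/2$. Up to a constant factor, their values at the origin are
\begin{equation}\label{osc}
\iint s^{\frac{d\alpha}2-2-\frac d2}e^{-\frac{ir^2}{4s}}\,(\text{cutoff})\,F(\phi(s-T,r))\,r^{d-1}\,dr\,ds.
\end{equation}
In the third part, the integral is understood as the limit as $j\to\infty$ with the extra factor $1-\chi(js)$. There $|\phi(s-T,r)|\gtrsim s$, so $|\partial_s^kF(\phi)|\lesssim s^{-k}$. Each integration by parts in $s$ gains a factor $s$. Hence the third part is $O(1)$ at the origin.

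In the fourth part we substitute $s=T+T^2\sigma$ and $r=1+Ty$. Then \eqref{osc} becomes
\begin{equation}\label{main}
e^{-\frac i{4T}}\,T^{3+2\alpha+\frac{d\alpha}2-\frac d2}\iint e^{i\varphi_T}A_T\,d\sigma\,dy,\qquad\varphi_T=\frac1{4T}-\frac{(1+Ty)^2}{4T(1+T\sigma)}.
\end{equation}
As $T\to0$, we have $\varphi_T\to\frac\sigma4-\frac y2$ and $A_T\to(4/e)^{1+\alpha}F(y^2+2i\sigma)$. The convergence is locally uniform, and it holds with all derivatives away from the origin.

Put $\varrho=y^2+|\sigma|$. On the support of $A_T$ we have $T\lesssim\varrho^{-1/2}$, $\partial_\sigma\varphi_T\sim1$ and $|\partial_\sigma^{k+1}\varphi_T|\lesssim T^k$. For $\varrho\gtrsim1$ we also have $|\partial_\sigma^kA_T|\lesssim\varrho^{1+\alpha-k/2}$. We integrate by parts repeatedly in $\sigma$ outside a neighborhood of the origin and apply dominated convergence. The integral in \eqref{main} then tends to $(4/e)^{1+\alpha}\mathcal J(1+\frac\alpha2,\frac\alpha2)$, where $\mathcal J$ is the oscillatory integral
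\[
\mathcal J(a,b)=\iint e^{i(\sigma/4-y/2)}(y^2+2i\sigma)^a(y^2-2i\sigma)^b\,d\sigma\,dy.
\]
The power of $T$ in \eqref{main} is negative exactly when $\alpha<\frac{d-6}{d+4}$. It remains to show that the limit is not zero.

\subsection{The limit does not vanish}

The function $\mathcal J$ is holomorphic for $\operatorname{Re}(a+b)>-\frac32$. It is the value of the Fourier transform of $Z^a\bar Z^b$, $Z=y^2+2i\sigma$, at a point near which this transform is continuous. For $a,b\in(-\frac14,0)$,
\[
Z^a\bar Z^b=\frac1{\Gamma(-a)\Gamma(-b)}\int_0^\infty\!\!\int_0^\infty p^{-a-1}q^{-b-1}e^{-(p+q)y^2-2i(p-q)\sigma}\,dp\,dq,
\]
and the integral converges absolutely when paired with a Schwartz function. The Fourier transform in $\sigma$ forces $p=q+\frac18$, and the transform in $y$ is Gaussian. With
\[
k(q)=(q+\tfrac18)^{-a-1}(2q+\tfrac18)^{-1/2}\exp\Big(-\frac1{16(2q+\frac18)}\Big),
\]
we obtain
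\[
\mathcal J(a,b)=\frac{\pi^{3/2}}{\Gamma(-a)\Gamma(-b)}\int_0^\infty q^{-b-1}k(q)\,dq=-\frac{\pi^{3/2}}{\Gamma(-a)\Gamma(1-b)}\int_0^\infty q^{-b}k'(q)\,dq.
\]
By analytic continuation, the last formula holds for $\operatorname{Re}(a+b)>-\frac32$ and $\operatorname{Re}b<1$.

Take $a=1+\frac\alpha2$ and $b=\frac\alpha2$. Then $1/\Gamma(-a)\ne0$. The function $s^{-1/2}e^{-1/(16s)}$ decreases for $s\ge\frac18$, so $k'<0$. Therefore $\mathcal J(1+\frac\alpha2,\frac\alpha2)\ne0$, and $|\Phi_T(0)|\to\infty$. This contradiction proves Theorem \ref{T2}.\qed

\end{document}
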